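\documentclass[letterpaper,11pt]{amsart}

\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\usepackage[alphabetic]{amsrefs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{question}[thm]{Question}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\def\Z{{\mathbf Z}}
\def\Q{{\mathbf Q}}
\def\C{{\mathbf C}}
\def\kk{{\mathbf k}}
\def\cA{\mathcal{A}}
\def\cO{\mathcal{O}}
\def\cX{\mathcal{X}}
\def\frb{\mathfrak{b}}
\def\frm{\mathfrak{m}}
\def\frp{\mathfrak{p}}
\def\frq{\mathfrak{q}}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
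\DeclareMathOperator{\tr}{tr}

\begin{document}

\begin{abstract}
We show that if a normal, positively graded complex algebra $R$ is simple as a module over its ring of differential operators, then $\Spec(R)$ is of klt type. In particular, $R$ has rational singularities. We assume neither that $R$ is $\Q$-Gorenstein, nor that its reductions mod $p$ are $F$-pure, and it is enough that $R$ contains a simple submodule. As an application, a normal projective variety that has a $D$-simple section ring is of Fano type. The proof goes through a lower bound for the $F$-pure thresholds on most reductions of $R$ to positive characteristic.
\end{abstract}

\title[$D$-simple graded rings]{$D$-simple normal graded rings are of klt type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Let $R$ be a domain of finite type over $\C$ and let $D_R$ be its ring of $\C$-linear differential operators, in the sense of Grothendieck. The ring $R$ is a left $D_R$-module, whose submodules are the ideals preserved by all differential operators. One says that $R$ is \emph{$D$-simple} if this module is simple. This holds if $R$ is smooth and, more generally, if $D_R$ is a simple ring. On the other hand, Bernstein, Gel'fand, and Gel'fand showed in \cite{BGG} that for the cone over a smooth plane cubic, every power of the ideal of the vertex is preserved by $D_R$. Which singularities are $D$-simple has been studied ever since, see for example \cite{LS} and \cite{SVdB}.

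In positive characteristic there is a precise answer for $F$-pure rings: by a theorem of Smith \cite{Smith}, an $F$-finite, $F$-pure domain is $D$-simple if and only if it is strongly $F$-regular. The counterpart of strong $F$-regularity in characteristic $0$ is the following condition. A normal variety $X$ is \emph{of klt type} if there is an effective $\Q$-divisor $\Gamma$ such that $K_X+\Gamma$ is $\Q$-Cartier and $(X,\Gamma)$ is klt (see \cite{dFH}). The extent to which Smith's theorem has an analogue over $\C$ is discussed in \cite{Hsiao}, \cite{BJNB}, and \cite{Mallory}. One implication fails: Mallory \cite{Mallory} showed that the cone over a smooth cubic surface, which is klt, is not $D$-simple. We are concerned with the other one.

\begin{question}\label{question}
If $R$ is normal and $D$-simple, is $\Spec(R)$ of klt type?
\end{question}

The results in this direction that we are aware of require $R$ to be $\Q$-Gorenstein. Under this assumption, Brenner, Jeffries, and N\'u\~nez-Betancourt \cite{BJNB} treated rings of dense $F$-pure type with positive differential signature (a quantitative form of $D$-simplicity), and Mallory \cite{Mallory} treated cones over smooth projective varieties.

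In this note we answer Question~\ref{question} for all graded rings. By a \emph{graded ring} we mean a finitely generated $\C$-algebra $R=\bigoplus_{n\geq 0}R_n$ with $R_0=\C$. The generators may have arbitrary positive degrees, and the singularities need not be isolated.

\begin{thm}\label{thm1}
If $R$ is a $D$-simple normal graded domain, then $\Spec(R)$ is of klt type. In particular, $R$ is Cohen--Macaulay, has rational singularities, and is of strongly $F$-regular type.
\end{thm}

We will prove the same conclusion assuming only that $R$ contains a simple $D_R$-submodule (see Theorem~\ref{thm2}), which is the case if $R$ has finite length over $D_R$. The behavior found in \cite{BGG} is thus completely general: every normal graded domain that is not of klt type has an infinite descending chain of ideals preserved by $D_R$.

For projective varieties we obtain the following consequence. Recall that a normal projective variety $Y$ is \emph{of Fano type} if there is a klt pair $(Y,\Gamma_Y)$, with $\Gamma_Y$ effective, such that $-(K_Y+\Gamma_Y)$ is ample.

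\begin{cor}\label{cor1}
Let $Y$ be a normal complex projective variety and $\mathcal L$ an ample line bundle on $Y$. If $R=\bigoplus_{n\geq 0}H^0(Y,\mathcal L^n)$ is $D$-simple, or just has finite length over $D_R$, then $Y$ is of Fano type.
\end{cor}

The proof is by reduction mod $p$. As in \cite{Smith} and \cite{MTW}, it relies on the fact that the reduction of a fixed differential operator commutes with $p$-th powers. The difficulty is that only finitely many operators can be reduced at once, and that we have no Frobenius splitting to start from. There are three ingredients. The first is a criterion for splitting: in dimension $d$, if the ring of operators that commute with $p$-th powers has a simple module of dimension $>p^{d-1}$, then the trace on this ring produces Frobenius splittings (see Proposition~\ref{prop_trace}). The second is a count of the primes that divide certain determinants built from differential operators. It shows that for most $p$ there is such a module, of dimension $p^d$ up to a power of $\log p$. This bounds the $F$-pure thresholds on the reduction from below by a negative power of $\log p$. Finally, we lift a boundary from one well-chosen prime and apply a theorem of Ma and Schwede \cite{MS}.

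The last step is related to the recent work of Ajit and Apsley \cite{AA}, who characterize singularities of klt type by the existence of a lower bound, independent of $p$, for the $F$-signatures of their reductions. Because of the logarithmic loss, their criterion does not apply here.

\section{A brief review of Frobenius splittings}\label{section_review}

In this section $R$ is a normal domain of dimension $d$, of finite type over an algebraically closed field $\kk$ of characteristic $p>0$. We put $X=\Spec(R)$ and $L=\Frac(R)$, and we fix a maximal ideal $\frm$. For a divisor $G$ on $X$, we write $R(G)$ for the fractional ideal of those $h\in L$ with $\dv(h)+G\geq 0$. We refer to \cite{HW} and \cite{SS} for $F$-pure and strongly $F$-regular pairs, and only list what we need.

Suppose that $R$ is finite over a polynomial subring $S=\kk[x_1,\ldots,x_d]$ and that $L$ is separable over $\Frac(S)$. The divisor $K$ of $dx_1\wedge\ldots\wedge dx_d$ is then an effective canonical divisor on $X$. Every $g\in L$ can be uniquely written as
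\begin{equation}\label{eq_basis}
g=\sum_{\alpha\in\{0,\ldots,p-1\}^d}g_{\alpha}^px^{\alpha},\quad\text{with}\quad g_{\alpha}\in L,
\end{equation}
and we put $\Phi(g)=g_{(p-1,\ldots,p-1)}$. If $q=p^e$, then by duality for the Frobenius morphism, the elements of $\Hom_R(F^e_*R,R)$ are precisely the maps
\begin{equation}\label{eq_maps}
g\mapsto \Phi^e(hg),\quad\text{with}\quad h\in R\big((1-q)K\big).
\end{equation}
If the image of the map (\ref{eq_maps}) is not contained in $\frm$, then the pair $\big(X,\tfrac{1}{q-1}\dv(h)-K\big)$ is $F$-pure at $\frm$. We will also use the following two facts:
\begin{enumerate}
\item[(F1)] If $c\in R$ is nonzero, $R_c$ is regular, and some element of $\Hom_R(F_*R,R)$ maps $c$ to $1$, then $R$ is strongly $F$-regular \cite[Theorem~3.3]{HH1}.
\item[(F2)] If $R$ is strongly $F$-regular and $(X,B)$ is $F$-pure at $\frm$, then $(X,\Gamma)$ is strongly $F$-regular at $\frm$ whenever $0\leq\Gamma\leq tB$ for some $t<1$ \cite[Proposition~2.2]{HW}.
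\end{enumerate}

The next lemma is a special case of the method by which Hochster and Huneke \cite{HH2} compare symbolic and ordinary powers in singular rings.

\begin{lem}\label{lem_symbolic}
Let $b_1,\ldots,b_r\in R$ be a basis of $L$ over $\Frac(S)$ and let $c\in S$ be a multiple of its discriminant. If $k\geq 0$ and $g\in c^pR(-kpK)$, then all $g_{\alpha}$ in (\ref{eq_basis}) lie in $R(-kK)$.
\end{lem}

\begin{proof}
By separability, $b_1^p,\ldots,b_r^p$ is also a basis of $L$ over $\Frac(S)$, and its discriminant is the $p$-th power of that of $b_1,\ldots,b_r$. Therefore
$$c^pR\subseteq\sum_iSb_i^p\subseteq\sum_{\alpha}R^px^{\alpha},$$
which is the assertion for $k=0$. In general, if $y\in R(kK)$, then $y^pg\in c^pR$, hence $yg_{\alpha}=(y^pg)_{\alpha}\in R$. Since this holds for all such $y$, we have $g_{\alpha}\in R(-kK)$.
\end{proof}

We return to characteristic $0$ by means of the following result of Ma and Schwede (see \cite[Theorems~6.21 and 6.27]{MS} and their application in \cite[Section~7]{MS}). What matters for us is that it applies to a single prime.

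\begin{thm}\label{thm_MS}
Let $V$ be a complete DVR of characteristic $0$, with uniformizer $p$ and algebraically closed residue field. Let $\cX$ be a normal integral scheme, flat and of finite type over $V$, with normal special fiber $\cX_p$. Let $\Gamma$ be an effective $\Q$-divisor on $\cX$, with no component in $\cX_p$, such that $K_{\cX}+\Gamma$ is $\Q$-Cartier of index prime to $p$. If $(\cX_p,\Gamma\vert_{\cX_p})$ is strongly $F$-regular at a closed point $x$, then the generic fiber of $(\cX,\Gamma)$ is klt at every point that specializes to $x$.
\end{thm}

\section{The proof of the main result}

We will deduce Theorem~\ref{thm1} and Corollary~\ref{cor1} from the following statement.

\begin{thm}\label{thm2}
Let $R$ be a normal graded domain and $X=\Spec(R)$. If $R$ contains a simple $D_R$-submodule, then there is an effective $\Q$-divisor $\Gamma$ on $X$, invariant under the $\C^*$-action, such that $K_X+\Gamma\sim_{\Q}0$ and $(X,\Gamma)$ is klt.
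\end{thm}

We begin with the splitting criterion. The description of the simple modules in terms of the summands of $F_*R$ is as in \cite{SVdB}. The use of the trace on a summand of rank prime to $p$ is familiar from modular representation theory, see \cite{BC}.

\begin{prop}\label{prop_trace}
Let $R$ be a normal domain of dimension $d$, of finite type over an algebraically closed field $\kk$ of characteristic $p$, and let $\frm$ be a maximal ideal. Let $\Lambda=\End_{R^p}(R)$ and let $W$ be a simple $\Lambda$-module, annihilated by a power of $\frm$, such that
$$\dim_{\kk}W>p^{d-1}.$$
If $g\in R$ is such that $gW\neq 0$, then there is $\varphi\in\Hom_R(F_*R,R)$ with $\varphi(g)\notin\frm$.
\end{prop}

\begin{proof}
Since $R$ is finite over $R^p$, both $\Lambda$ and $\Hom_R(F_*R,R)$ commute with completion at $\frm$. We may thus replace $R$ by its completion, which is a normal domain by excellence. Then $Z=R^p$ is a complete normal local domain and $R$ is a finite torsion-free $Z$-module of rank $p^d$.

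Every $\psi\in\Lambda$ acts on the $\Frac(Z)$-vector space $R\otimes_Z\Frac(Z)$, and we denote by $\tr(\psi)$ its trace. The eigenvalues of $\psi$ are integral over $Z$, and $Z$ is normal, hence $\tr(\psi)\in Z$.

By the Krull--Schmidt theorem, we can write $R\simeq\bigoplus_iM_i^{\oplus m_i}$, where the $M_i$ are pairwise non-isomorphic indecomposable $Z$-modules. The rings $\End_Z(M_i)$ are local, with residue field $\kk$, and the quotient of $\Lambda$ by its Jacobson radical is $\prod_i{\rm Mat}_{m_i}(\kk)$. Suppose that $W$ is the simple module of the factor with $i=1$. Since $m_1=\dim_{\kk}W>p^{d-1}$, the rank $\rho$ of $M_1$ satisfies $0<\rho<p$.

Let $\pi\in\Lambda$ be the projection onto one copy of $M_1$. We have $\tr(\pi)=\rho$ and $\pi W=\kk v$ for some $v\neq 0$. Choose $v'\in W$ with $gv'\neq 0$. Since $W$ is simple, there are $\psi_1,\psi_2\in\Lambda$ with $\psi_1v=v'$ and $\psi_2gv'=v$. Consider the $Z$-linear map
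$$\varphi\colon R\to Z,\quad \varphi(h)=\tr(\pi\psi_2h\psi_1\pi).$$
The element $\pi\psi_2g\psi_1\pi$ of the local ring $\pi\Lambda\pi=\End_Z(M_1)$ fixes $v$. It is therefore equal to $\pi+\theta$, with $\theta$ in the radical of this ring.

The subring $Z[\theta]\subseteq\End_Z(M_1)$ is commutative, finite over $Z$, and without nontrivial idempotents. Hence it is local, and $\theta$ lies in its maximal ideal. If $\lambda$ is an eigenvalue of $\theta$ on $M_1\otimes_Z\Frac(Z)$, then $Z[\lambda]$ is a quotient of $Z[\theta]$, so that $\lambda$ is not a unit. The eigenvalues generate a domain that is finite over $Z$, hence local, and they all lie in its maximal ideal. It follows that $\tr(\theta)$ is in the maximal ideal of $Z$. Therefore $\varphi(g)=\rho+\tr(\theta)$ is a unit, and we obtain the required map by composing with the inverse of the Frobenius isomorphism $R\to Z$.
\end{proof}

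From now on $R$ is as in Theorem~\ref{thm2}, of dimension $d\geq 1$ and with fraction field $L$, and $M\subseteq R$ is a simple $D_R$-submodule. The ring $D_R$ is $\Z$-graded. Since $M$ is preserved by the Euler operator, it is a homogeneous ideal. Let $n_0$ be minimal such that $M_{n_0}\neq 0$, let $u_1,\ldots,u_t$ be a basis of $M_{n_0}$, and put $u=u_1$. We first show that finitely many operators are enough to bring every element of $M$ down to $u$.

\begin{lem}\label{lem_words}
There are homogeneous operators $P_1,\ldots,P_l\in D_R$ of negative degree and operators $Q_1,\ldots,Q_t\in D_R$ of degree $0$, with $Q_i(u_j)=\delta_{ij}u$, that have the following property. For every $n\geq 0$ and every nonzero $g\in R_n$, there is a product
\begin{equation}\label{eq_word}
w=Q_iP_{j_1}\cdots P_{j_s}
\end{equation}
of degree $-n$ such that $w(gu)\neq 0$.
\end{lem}

\begin{proof}
A $D_R$-linear endomorphism of $M$ is multiplication by an element of $L$ that is annihilated by all derivations, hence by a constant. The Jacobson density theorem thus gives operators $Q_i$ with $Q_i(u_j)=\delta_{ij}u$, and we may replace them by their components of degree $0$.

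The ring $D_L$ of differential operators on $L$ is left Noetherian, since its associated graded ring is a polynomial ring over $L$. The left ideal of $D_L$ generated by the homogeneous elements of negative degree of $D_R$ is therefore generated by finitely many of them, say $P_1,\ldots,P_l$. If $h\in M$ is nonzero and homogeneous of degree $>n_0$, then $u\in D_Rh$, hence some operator of negative degree does not annihilate $h$. It follows that $P_j(h)\neq 0$ for some $j$. Starting with $h=gu$ and repeating this, we arrive at a nonzero element of $M_{n_0}$, and one of the $Q_i$ does not annihilate it.
\end{proof}

We refer to the products (\ref{eq_word}) as \emph{words}. A word of degree $-n$ has at most $n+1$ factors.

We next fix the remaining data and a model for them. Choose a homogeneous system of parameters $x_1,\ldots,x_d$ and put
$$S=\C[x_1,\ldots,x_d],\quad K=\dv(dx_1\wedge\ldots\wedge dx_d),\quad \delta=\sum_i\deg(x_i).$$
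Choose homogeneous elements of $R$ that form a basis of $L$ over $\Frac(S)$. Their discriminant is homogeneous, and $R$ is \'etale over $S$ where it does not vanish. We can thus find a nonzero homogeneous multiple $c\in S$ of the discriminant, of positive degree, such that $\dv(c)\geq K$. Let $a_1,\ldots,a_m$ be homogeneous generators of the ideal $R\big(K-\dv(c)\big)$. For $h\in R$ and $k\geq 1$, we have
\begin{equation}\label{eq_symbolic}
h\in R(-kK)\quad\text{if and only if}\quad ha^{\gamma}\in c^kR\ \text{ for all }\gamma\in\Z_{\geq 0}^m\text{ with }|\gamma|=k.
\end{equation}
Write $R=\C[y]/(F_1,\ldots,F_r)$, where $y$ is a finite set of variables of positive degrees and the $F_i$ are homogeneous. We lift $c$, the $a_i$, and the $u_i$ to homogeneous polynomials. We also lift the $P_i$ and the $Q_i$ to homogeneous elements of $\C\langle y,\partial_y\rangle$ that preserve $(F_1,\ldots,F_r)$.

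Let $A\subseteq\C$ be a finitely generated $\Z$-algebra over which all these data, as well as generators of $M$, are defined. We get $R_A=A[y]/(F_1,\ldots,F_r)$ and a homogeneous ideal $M_A\subseteq R_A$, whose component of lowest degree is spanned by the $u_i$. After enlarging $A$, we may assume the following.
\begin{enumerate}
\item[i)] $R_A$ is flat over $A$ and finite over $A[x_1,\ldots,x_d]$. Its geometric fibers are normal domains of dimension $d$. In each of them $c$ is nonzero and the chosen basis is still a basis, with discriminant dividing $c$.
\item[ii)] On the smooth locus of $\Spec(R_A)$ over $A$, the form $dx_1\wedge\ldots\wedge dx_d$ defines a relative Cartier divisor $K$, and the $a_i$ generate $\cO\big(K-\dv(c)\big)$. In particular, (\ref{eq_symbolic}) holds in every geometric fiber.
\item[iii)] The $P_i$ and the $Q_i$ act on $R_A$ and preserve $M_A$, and there is an $A$-linear form $\chi$ on $(R_A)_{n_0}$ with $\chi(u)=1$.
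\item[iv)] $A$ is smooth over $\Z$, and it is finite over a polynomial ring $\Z[1/N][z_1,\ldots,z_s]$.
\end{enumerate}
Here i) and ii) follow from the usual spreading out results, and iv) from generic smoothness and Noether normalization. Condition iii) involves only finitely many relations: an operator of order $\leq e$ preserves an ideal as soon as it maps into the ideal the products of the generators with the monomials that have at most $e$ factors.

For every prime $p\nmid N$, we choose a minimal prime $\frp$ over $pA$. Then $A_{\frp}$ is a DVR with uniformizer $p$, whose valuation we denote by $\ord_p$. Let $\kk_p$ be an algebraic closure of its residue field, let $R_p=R_A\otimes_A\kk_p$, and let $\frm_p$ be the homogeneous maximal ideal of $R_p$. We keep the notation $c$, $u$, $K$, etc.\ for the reductions. All primes below are assumed not to divide $N$, and $C,C_1,C_2,\ldots$ denote positive constants that only depend on the data fixed so far.

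Let $E\subseteq A$ be a finite set containing the coefficients of the chosen polynomials and operators, and the values of $\chi$ on the monomials of degree $n_0$. Given $H\geq 1$, we say that $a\in A$ has \emph{size at most $H$} if it is a polynomial with integer coefficients in the elements of $E$, of degree $\leq H$ and with the sum of the absolute values of the coefficients $\leq e^H$. Sizes add under multiplication. Moreover, an $h\times h$ determinant whose entries have size at most $H$ has size at most $hH+h\log h$.

\begin{lem}\label{lem_size}
If $a\in A$ is nonzero and has size at most $H$, then $\sum_p\ord_p(a)\log p\leq CH$.
\end{lem}

\begin{proof}
Choose $e$ such that the elements of $N^eE$ are integral over $\Z[z]$. Then $a'=N^{e\lfloor H\rfloor}a$ is integral over $\Z[z]$, and its norm from $\Frac(A)$ to $\Q(z)$ is a nonzero polynomial $G\in\Z[z]$. Let $\zeta$ be a point of the torus $|z_1|=\ldots=|z_s|=1$ with algebraically independent coordinates. The value $G(\zeta)$ is the product of the images of $a'$ under the embeddings $\Frac(A)\hookrightarrow\C$ that send $z$ to $\zeta$. By integrality, the images of the elements of $E$ under these embeddings are bounded independently of $\zeta$. Hence $|G(\zeta)|\leq e^{CH}$. Since such points are dense in the torus, all coefficients of $G$ have absolute value $\leq e^{CH}$.

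On the other hand, $G/a'$ is integral over $\Z[z]$, so it lies in the normal ring $A$. Therefore $\ord_p(G)\geq\ord_p(a)$. By going-down we have $\frp\cap\Z[z]=(p)$, hence $p^{\ord_p(G)}$ divides all coefficients of $G$. The assertion follows.
\end{proof}

We can now prove the estimate on which the argument rests. In terms of $F$-pure thresholds, it says that for most primes $p$, the threshold of $c$ on $R_p$ is at least a constant times $(\log p)^{-2d-1}$. We compare the size of a determinant with its divisibility by primes, as in the determinant method (see \cite{HB}).

\begin{prop}\label{prop_estimate}
Let $T\gg 0$ and $j=\lfloor T/(\log T)^{2d+1}\rfloor$. For all primes $p\in[T,2T]$, with at most $CT/(\log T)^2$ exceptions, there is $\varphi\in\Hom_{R_p}(F_*R_p,R_p)$ such that $\varphi(c^j)\notin\frm_p$.
\end{prop}

\begin{proof}
We first attach a simple module to every prime $p$. Since the $\partial_y$ commute with $p$-th powers, the reductions of the $P_i$ and of the $Q_i$ lie in $\Lambda_p=\End_{(R_p)^p}(R_p)$. Let $\cA_p\subseteq\Lambda_p$ be the graded subalgebra that they generate together with $R_p$, and let $U=\cA_pu$. This is a homogeneous ideal contained in $M_AR_p$. In particular, it is zero in degrees $<n_0$, and its part of degree $n_0$ lies in the span of the $u_i$.

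Let $U'\subseteq U$ be the largest graded $\cA_p$-submodule that is zero in degree $n_0$. It contains $(x_1^p,\ldots,x_d^p)U$, hence $U/U'$ has finite dimension, and it does not contain $u$. We claim that $U/U'$ is a simple $\cA_p$-module. Consider a nonzero element of $U/U'$. By the definition of $U'$, some homogeneous element of $\cA_p$ maps its component of top degree to a nonzero element of degree $n_0$. The other components are then mapped to $0$. By applying a suitable $Q_i$ we obtain a nonzero multiple of $u$, which proves the claim. We put
$$J_p=\{g\in R_p\mid gu\in U'\}\quad\text{and}\quad\ell_p=\dim_{\kk_p}(R_p/J_p)\leq\dim_{\kk_p}(U/U').$$

We now show that $\ell_p$ is large for most $p$. Let $h_n=\dim_{\C}R_n$. Consider the matrix over $A$ whose rows are indexed by the monomials $g$ of degree $n$ in the variables $y$, whose columns are indexed by the words $w$ of degree $-n$, and whose entries are $\chi\big(w(gu)\big)$. Since $w(gu)$ is a multiple of $u$, Lemma~\ref{lem_words} implies that this matrix has rank $h_n$. Let $\mu_n\in A$ be a nonzero $h_n\times h_n$ minor.

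When one of the $P_i$ or $Q_i$ is applied to a monomial of degree $\leq n+n_0$, the result is a sum of a bounded number of terms. Each of them is the product of a monomial, an element of $E$, and an integer bounded by a fixed power of $n+2$. Since a word has at most $n+1$ factors, the entries of our matrix have size at most $C_1(n+1)\log(n+2)$. As $h_n$ grows polynomially, $\mu_n$ has size at most $C_2h_n(n+1)\log(n+2)$.

On the other hand, if $g\in J_p$ has degree $n$, then $w(gu)=0$ in $R_p$ for every word $w$ of degree $-n$. The rank of the matrix modulo $\frp$ is thus at most $\dim_{\kk_p}(R_p/J_p)_n$, and therefore
\begin{equation}\label{eq_order}
\ord_p(\mu_n)\geq h_n-\dim_{\kk_p}(R_p/J_p)_n.
\end{equation}
Let us put
$$\nu=\lfloor T/(\log T)^2\rfloor,\quad h=\sum_{n\leq\nu}h_n,\quad\text{and}\quad\mu=\prod_{n\leq\nu}\mu_n.$$
Then $\mu$ has size at most $C_3h\nu\log T$, and (\ref{eq_order}) gives $\ord_p(\mu)\geq h-\ell_p$. Every prime $p\geq T$ with $\ell_p\leq h/2$ thus contributes at least $\tfrac{1}{2}h\log T$ to the sum in Lemma~\ref{lem_size}. It follows that there are at most $C\nu$ such primes. For all other $p\in[T,2T]$, we have
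\begin{equation}\label{eq_length}
\ell_p>\frac{h}{2}\geq\frac{T^d}{C_4(\log T)^{2d}}.
\end{equation}

Fix a prime for which (\ref{eq_length}) holds. We claim that $c^j\notin J_p$. Otherwise $R_p/J_p$ would be a module over $\kk_p[x]/(c^j,x_1^p,\ldots,x_d^p)$, with a number of generators bounded independently of $p$. If $x^{\beta}$ is the initial monomial of $c\in\kk_p[x]$ for some monomial order, then this ring has dimension at most $j|\beta|p^{d-1}$ over $\kk_p$. We would get $\ell_p\leq C_5T^d/(\log T)^{2d+1}$, contradicting (\ref{eq_length}) for $T\gg 0$. Hence $c^j$ acts nontrivially on $U/U'$.

For $e\gg 0$, the ideal $\frq=(x_1^{pe},\ldots,x_d^{pe})R_p$ satisfies $U\cap\frq\subseteq U'$. Therefore $U/U'$ is a simple $\cA_p$-subquotient of $R_p/\frq$, which is a $\Lambda_p$-module of finite length. By the Jordan--H\"older theorem, $U/U'$ is an $\cA_p$-subquotient of a simple $\Lambda_p$-subquotient $W$ of $R_p/\frq$. We thus have $c^jW\neq 0$, and (\ref{eq_length}) gives $\dim_{\kk_p}W\geq\ell_p>p^{d-1}$ for $T\gg 0$. We conclude by Proposition~\ref{prop_trace}.
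\end{proof}

The splitting that we have constructed corresponds to an element of $R_p\big((1-p)K\big)$, and there is no reason for this to lift to characteristic $0$. We will approximate it by elements of $R_p(-kK)$, with $k$ a power of $\log p$. The next lemma shows that these do lift, for most $p$. Let $\kappa=\delta+2\deg(c)$. We say that an element of $R_p(-kK)$ is \emph{liftable} if it is the reduction of a homogeneous element of $R_A\otimes_AA_{\frp}$ that lies in $R(-kK)$.

\begin{lem}\label{lem_lift}
For every $k\geq 2$ and all primes $p$, with at most $k^C$ exceptions, every homogeneous element of $R_p(-kK)$ of degree $\leq\kappa k$ is a $\kk_p$-linear combination of liftable elements.
\end{lem}

\begin{proof}
Fix $n\leq\kappa k$. By (\ref{eq_symbolic}), a polynomial $h$ of degree $n$ represents an element of $R(-kK)$ if and only if there are homogeneous polynomials $g_{\gamma}$ and $g_{\gamma,i}$, of the appropriate degrees, such that
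$$ha^{\gamma}=c^kg_{\gamma}+\sum_iF_ig_{\gamma,i}\quad\text{for all }\gamma\text{ with }|\gamma|=k.$$
The same holds over $\kk_p$. This is a homogeneous linear system over $A$ in the coefficients of $h$, $g_{\gamma}$, and $g_{\gamma,i}$. It has at most $k^{C_1}$ equations and unknowns, and its matrix has entries of size at most $C_2k$. A nonzero minor of maximal order thus has size at most $k^{C_3}$. By Lemma~\ref{lem_size}, this minor is a unit in $A_{\frp}$ for all but at most $k^{C_4}$ primes. When it is a unit, the solutions over $\kk_p$ are spanned by the reductions of the solutions over $A_{\frp}$. We obtain the assertion by letting $n$ vary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $T\gg 0$, let $j$ be as in Proposition~\ref{prop_estimate}, and let $k=\lceil(\log T)^{2d+2}\rceil$. There are at least $T/(2\log T)$ primes in $[T,2T]$. We may therefore choose one of them, say $p$, that is an exception neither in Proposition~\ref{prop_estimate}, nor in Lemma~\ref{lem_lift}. Since $T\gg 0$, we have
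\begin{equation}\label{eq_jk}
k<p\quad\text{and}\quad k(j-1)\geq p+k.
\end{equation}

We apply to $R_p$ the discussion in Section~\ref{section_review}. By Proposition~\ref{prop_estimate}, there is $h\in R_p\big((1-p)K\big)$ with $\Phi(hc^j)\notin\frm_p$. Note that $\Phi$ maps a homogeneous element of degree $n$ to one of degree $\big(n-(p-1)\delta\big)/p$. After replacing $h$ by a scalar multiple of one of its homogeneous components, we may thus assume that
$$\Phi(hc^j)=1\quad\text{and}\quad\deg(h)\leq(p-1)\delta.$$
Since $(R_p)_c$ is regular, (F1) implies that $R_p$ is strongly $F$-regular.

Let $\frb\subseteq R_p$ be the ideal generated by the liftable elements of $R_p(-kK)$. As $\dv(c)\geq K$, we have $(hc)^k\in R_p(-kpK)$. It follows from Lemma~\ref{lem_symbolic} that
$$h^kc^{p+k}=\sum_{\alpha}g_{\alpha}^px^{\alpha},\quad\text{with}\quad g_{\alpha}\in R_p(-kK).$$
The $g_{\alpha}$ are homogeneous, of degree at most $\tfrac{1}{p}\big(k(p-1)\delta+(p+k)\deg(c)\big)\leq\kappa k$. By our choice of $p$, they lie in $\frb$. Using (\ref{eq_jk}), we get
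\begin{equation}\label{eq_containment}
(hc^{j-1})^k\in\frb^p\subseteq\frb^{p-1}.
\end{equation}

Since $p$ is prime to $k(p-1)$, we can choose $q=p^e>1$ such that $k$ divides $b=\tfrac{q-1}{p-1}$. By iterating the map $g\mapsto\Phi(hc^jg)$, we see that $\Phi^e\big((hc^j)^b\big)=1$, while (\ref{eq_containment}) gives
$$(hc^j)^b\in c^b\frb^{(q-1)/k}.$$
There is thus a product $\sigma$ of $(q-1)/k$ liftable elements such that $\Phi^e(\sigma c^bR_p)\not\subseteq\frm_p$. Note that $\sigma\in R_p\big((1-q)K\big)$. If we put
$$B=\tfrac{1}{q-1}\dv(\sigma)-K+\tfrac{1}{p-1}\dv(c),$$
then $\big(\Spec(R_p),B\big)$ is $F$-pure at $\frm_p$.

By construction, $\sigma$ is the reduction of a homogeneous element $\widetilde{\sigma}\in R_A\otimes_AA_{\frp}$ that lies in $R\big((1-q)K\big)$. Let $V$ be a complete DVR dominating $A_{\frp}$, with uniformizer $p$ and residue field $\kk_p$. On $\cX=\Spec(R_A\otimes_AV)$, we consider
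\begin{equation}\label{eq_Gamma}
\Gamma=\frac{p}{p+1}\left(\frac{1}{q-1}\dv(\widetilde{\sigma})-K\right)+\frac{1}{p+1}\big(\dv(c)-K\big).
\end{equation}
Since $\sigma$ and $c$ are nonzero in $R_p$, the special fiber $\cX_p$ does not appear in $\Gamma$, and both summands are effective. Moreover, $(p+1)(q-1)(K+\Gamma)$ is a principal divisor, so the index of $K_{\cX}+\Gamma$ is prime to $p$. The restriction of $\Gamma$ to $\cX_p$ can be computed on the smooth locus of $\cX$ over $V$, and it is given by the same formula, with $\sigma$ in place of $\widetilde{\sigma}$. Therefore
$$0\leq\Gamma\vert_{\cX_p}\leq\tfrac{p}{p+1}B,$$
and (F2) shows that $(\cX_p,\Gamma\vert_{\cX_p})$ is strongly $F$-regular at $\frm_p$.

By Theorem~\ref{thm_MS}, the generic fiber of $(\cX,\Gamma)$ is klt at the vertex. This pair is defined over $\Frac(A)$, and being klt is not affected by extensions of the ground field in characteristic $0$. Hence (\ref{eq_Gamma}) defines an effective $\Q$-divisor $\Gamma$ on $X$, with $K_X+\Gamma\sim_{\Q}0$, such that $(X,\Gamma)$ is klt at the vertex. Since $\widetilde{\sigma}$, $c$, and the $x_i$ are homogeneous, $\Gamma$ is $\C^*$-invariant. The non-klt locus of $(X,\Gamma)$ is thus a closed invariant subset that does not contain the vertex, hence it is empty.
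\end{proof}

It remains to deduce the statements in the Introduction.

\begin{proof}[Proof of Theorem~\ref{thm1}]
The first assertion is a special case of Theorem~\ref{thm2}. The underlying variety of a klt pair has rational singularities, hence it is Cohen--Macaulay (see \cite[Section~2.5]{Kollar}), and it is of strongly $F$-regular type by \cite{Takagi}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
The ring $R$ is a normal graded domain that contains a simple $D_R$-submodule. The divisor $\Gamma$ given by Theorem~\ref{thm2} is invariant, so it is the cone over an effective $\Q$-divisor $\Gamma_Y$ on $Y$ (we may assume that $\dim(Y)\geq 1$). Since $K_X+\Gamma$ is $\Q$-Cartier, we have $K_Y+\Gamma_Y\sim_{\Q}-a\mathcal L$ for some $a\in\Q$. The cone $(X,\Gamma)$ is klt if and only if $a>0$ and $(Y,\Gamma_Y)$ is klt, see \cite[Section~3.1]{Kollar}. Hence $Y$ is of Fano type.
\end{proof}

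\begin{eg}
The normality assumption in Theorem~\ref{thm1} is not a consequence of $D$-simplicity. The ring of differential operators on $\C[t^2,t^3]$ is simple (see \cite{SmSt}), hence this graded ring is $D$-simple, but it does not have rational singularities.
\end{eg}

\begin{eg}
The bound in Proposition~\ref{prop_trace} is optimal. Let $\kk$ be algebraically closed, of characteristic $p$, and let
$$R=\kk[x,y,z]/(z^p+x^{p+1}+y^{p+1}).$$
This is a normal surface. Since its equation lies in $(x^p,y^p,z^p)$, Fedder's criterion shows that it is not $F$-pure at the origin. On the other hand, we have $R^p\subseteq\kk[x,y]$, and $R$ is free of rank $p$ over $\kk[x,y]$. Therefore $\End_{R^p}(R)$ contains ${\rm Mat}_p(\kk)$, and all its simple modules have dimension at least $p=p^{d-1}$.
\end{eg}

\begin{rmk}
Theorem~\ref{thm2} also applies if $D_R$ has a smallest nonzero two-sided ideal $\mathcal I$, for example if it has only finitely many two-sided ideals. Indeed, if $J\subseteq R$ is a nonzero $D_R$-submodule, then the annihilator of $R/J$ in $D_R$ contains $J$, hence it contains $\mathcal I$. Therefore $\mathcal IR\subseteq J$, and we see that $\mathcal IR$ is a simple submodule of $R$.
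\end{rmk}

\begin{rmk}
We do not settle Question~\ref{question} for rings without a grading. The essential use of the grading is in Lemma~\ref{lem_words}, which provides a fixed finite set of operators that brings an element of degree $n$ down to the lowest degree in at most $n$ steps. We do not know whether $D$-simplicity implies a linear bound of this kind for an arbitrary normal singularity.
\end{rmk}

\section*{References}
\begin{biblist}

\bib{AA}{article}{
   author={Ajit, R.},
   author={Apsley, D.},
   title={Uniform positivity of the $F$-signature and pure descent of klt singularities},
   journal={preprint arXiv:2611.26163},
   date={2026},
}

\bib{BC}{article}{
   author={Benson, D. J.},
   author={Carlson, J. F.},
   title={Nilpotent elements in the Green ring},
   journal={J. Algebra},
   volume={104},
   date={1986},
   pages={329--350},
}

\bib{BGG}{article}{
   author={Bernstein, I. N.},
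   author={Gel'fand, I. M.},
   author={Gel'fand, S. I.},
   title={Differential operators on a cubic cone},
   journal={Uspehi Mat. Nauk},
   volume={27},
   date={1972},
   pages={185--190},
}

\bib{BJNB}{article}{
   author={Brenner, H.},
   author={Jeffries, J.},
   author={N\'u\~nez-Betancourt, L.},
   title={Quantifying singularities with differential operators},
   journal={Adv. Math.},
   volume={358},
   date={2019},
   pages={106843},
}

\bib{dFH}{article}{
   author={de Fernex, T.},
   author={Hacon, C. D.},
   title={Singularities on normal varieties},
   journal={Compos. Math.},
   volume={145},
   date={2009},
   pages={393--414},
}

\bib{HW}{article}{
   author={Hara, N.},
   author={Watanabe, K.-i.},
   title={F-regular and F-pure rings vs. log terminal and log canonical singularities},
   journal={J. Algebraic Geom.},
   volume={11},
   date={2002},
   pages={363--392},
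}

\bib{HB}{article}{
   author={Heath-Brown, D. R.},
   title={The density of rational points on curves and surfaces},
   journal={Ann. of Math. (2)},
   volume={155},
   date={2002},
   pages={553--595},
}

\bib{HH1}{article}{
   author={Hochster, M.},
   author={Huneke, C.},
   title={Tight closure and strong $F$-regularity},
   journal={M\'em. Soc. Math. France (N.S.)},
   volume={38},
   date={1989},
   pages={119--133},
}

\bib{HH2}{article}{
   author={Hochster, M.},
   author={Huneke, C.},
   title={Comparison of symbolic and ordinary powers of ideals},
   journal={Invent. Math.},
   volume={147},
   date={2002},
   pages={349--369},
}

\bib{Hsiao}{article}{
   author={Hsiao, J.-C.},
   title={A remark on bigness of the tangent bundle of a smooth projective variety and $D$-simplicity of its section rings},
   journal={J. Algebra Appl.},
   volume={14},
   date={2015},
   pages={1550098},
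}

\bib{Kollar}{book}{
   author={Koll\'ar, J.},
   title={Singularities of the minimal model program},
   series={Cambridge Tracts in Mathematics},
   volume={200},
   publisher={Cambridge University Press, Cambridge},
   date={2013},
}

\bib{LS}{article}{
   author={Levasseur, T.},
   author={Stafford, J. T.},
   title={Rings of differential operators on classical rings of invariants},
   journal={Mem. Amer. Math. Soc.},
   volume={81},
   date={1989},
   number={412},
}

\bib{MS}{article}{
   author={Ma, L.},
   author={Schwede, K.},
   title={Singularities in mixed characteristic via perfectoid big Cohen--Macaulay algebras},
   journal={Duke Math. J.},
   volume={170},
   date={2021},
   pages={2815--2890},
}

\bib{Mallory}{article}{
   author={Mallory, D.},
   title={Bigness of the tangent bundle of del Pezzo surfaces and $D$-simplicity},
   journal={Algebra Number Theory},
   volume={15},
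   date={2021},
   pages={2019--2036},
}

\bib{MTW}{article}{
   author={Musta\c{t}\u{a}, M.},
   author={Takagi, S.},
   author={Watanabe, K.-i.},
   title={F-thresholds and Bernstein-Sato polynomials},
   conference={title={European Congress of Mathematics}},
   book={publisher={Eur. Math. Soc., Z\"urich}},
   date={2005},
   pages={341--364},
}

\bib{SS}{article}{
   author={Schwede, K.},
   author={Smith, K. E.},
   title={Globally $F$-regular and log Fano varieties},
   journal={Adv. Math.},
   volume={224},
   date={2010},
   pages={863--894},
}

\bib{Smith}{article}{
   author={Smith, K. E.},
   title={The $D$-module structure of $F$-split rings},
   journal={Math. Res. Lett.},
   volume={2},
   date={1995},
   pages={377--386},
}

\bib{SVdB}{article}{
   author={Smith, K. E.},
   author={Van den Bergh, M.},
   title={Simplicity of rings of differential operators in prime characteristic},
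   journal={Proc. London Math. Soc. (3)},
   volume={75},
   date={1997},
   pages={32--62},
}

\bib{SmSt}{article}{
   author={Smith, S. P.},
   author={Stafford, J. T.},
   title={Differential operators on an affine curve},
   journal={Proc. London Math. Soc. (3)},
   volume={56},
   date={1988},
   pages={229--259},
}

\bib{Takagi}{article}{
   author={Takagi, S.},
   title={An interpretation of multiplier ideals via tight closure},
   journal={J. Algebraic Geom.},
   volume={13},
   date={2004},
   pages={393--415},
}

\end{biblist}
\end{document}
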